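\documentclass[leqno,10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\Diff}{\operatorname{Diff}}

\begin{document}

\title[Characteristic classes at the critical H\"older exponents]{Characteristic Classes of Foliations at the Critical H\"older Exponents. Application to Haefliger's Classifying Space}
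\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every integer $k\geq 2$ we construct real characteristic classes of degree $k+1$ for transversely oriented codimension one foliations of class $C^{1+1/k}$. Like Dixmier traces, they are coefficients of a logarithmic divergence, and they vanish in class $C^r$ for all $r>1+1/k$. We compute them for a family of mutually bi-Lipschitz conjugate foliations of closed $(k+1)$-manifolds, on which they take all real values. Consequently, the $(k+1)$-th homology group of Haefliger's classifying space $B\Gamma^{1+1/k}$ surjects onto $\R$, and its real cohomology in this degree is infinite dimensional. In particular, Tsuboi's theorem that $B\Gamma^1$ is contractible does not extend to any range $1\leq r<1+\epsilon$.
\end{abstract}

\maketitle

\section{Introduction}
The homotopy theory of foliations turns questions of existence and classification into questions about the classifying spaces of Haefliger~\cite{Ha}. We write $B\Gamma^r$ for the space that corresponds to transversely oriented codimension one foliations of class $C^r$. Its cohomology classes are the characteristic classes of such foliations.

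For $r\geq 2$ there is the Godbillon--Vey class~\cite{GV}. Thurston~\cite{Th} showed that it varies continuously, so that we have a surjection
\begin{equation}\label{eq:Intro.GV}
 \operatorname{gv}:H_3(B\Gamma^r;\Z)\longrightarrow \R .
\end{equation}
Hurder--Katok~\cite{HK} extended this class to all $r>\frac32$, and its natural domain of definition was studied further by Tsuboi~\cite{Ts92}. At the other end of the scale, Tsuboi~\cite{Ts89} proved that
\begin{equation}\label{eq:Intro.Tsuboi}
 B\Gamma^1 \ \text{is weakly contractible}.
\end{equation}
Thus $C^1$ foliations have no characteristic classes at all.

What becomes of~(\ref{eq:Intro.Tsuboi}) for $r>1$ is one of the problems singled out in Hurder's survey~\cite[\S1, \S4]{Hu}. The first question to ask is whether contractibility persists up to the Hurder--Katok threshold, or at least for $r$ close to $1$. To our knowledge, the literature contains no non-zero cohomology class of positive degree on $B\Gamma^r$ for $1<r\leq \frac32$.

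We give a negative answer by exhibiting characteristic classes at each of the exponents
\begin{equation*}
 r=1+\frac1k, \qquad k=2,3,4,\ldots .
\end{equation*}
They live in degree $k+1$, and they exist because of a borderline divergence. If $a_1,\ldots,a_k$ are $\frac1k$-H\"older functions, then a product of $k$ increments at scale $t$ is $\operatorname{O}(t)$, and so its integral against $t^{-2}dt$ diverges at most logarithmically. Given an extended limit $\omega$, we may therefore set
\begin{equation}\label{eq:Intro.density}
 \Lambda_\omega(a_1,\ldots,a_k)=\lim_{L\to\omega}\frac1L\bigg(\int_{e^{-L}}^{t_0}\det\big(a_l(x+it)-a_l(x)\big)_{1\leq i,l\leq k}\,\frac{dt}{t^2}\bigg)dx .
\end{equation}
This measure does not depend on the choice of the coordinate $x$ (Proposition~\ref{prop:density}). Applying it to the logarithmic derivatives of the holonomy maps gives a class $c_\omega\in H^{k+1}(B\Gamma^{1+1/k};\R)$.

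Our main result (Theorem~\ref{thm:main}) is that, for every $k\geq 2$ and every $\omega$, we have a surjection
\begin{equation}\label{eq:Intro.main}
 c_\omega: H_{k+1}\big(B\Gamma^{1+1/k};\Z\big)\longrightarrow \R .
\end{equation}
Every real number is attained on a foliation of a closed $(k+1)$-manifold, and these foliations can be chosen to be mutually bi-Lipschitz conjugate. Moreover, infinitely many of the classes $c_\omega$ are linearly independent. We thus get an analogue of~(\ref{eq:Intro.GV}) in every dimension $\geq3$. We also get foliations that are not cobordant to any foliation of a higher H\"older class (Corollary~\ref{cor:cobordism}).

The main difficulty is to find cycles that detect $c_\omega$. The holonomy has to oscillate in $k$ independent ways, at all small scales and on a set of positive measure, while satisfying the relations of a group with homology in degree $k+1$. We start from the suspension of a codimension one Anosov automorphism of the $k$-torus, and we blow up a leaf. Inside the resulting gaps the holonomy can be deformed without breaking any relation. The deformation is prescribed by a map $\Phi:\Sigma\to\R^k$, where $\Sigma=\bS^{k-2}\times\bS^1$ plays the role of the boundary at infinity of the leaf. It is of class $C^{1+1/k}$ provided the expanding eigenvalues are close enough to each other. The characteristic number of the deformed foliation is given by an integration formula (Proposition~\ref{prop:formula}),
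\begin{equation}\label{eq:Intro.formula}
 \big\langle c_\omega(\sF_\rho),[M_\rho]\big\rangle=\pm k!\,\kappa\int_\Sigma \Phi_1\,d\Phi_2\wedge\cdots\wedge d\Phi_k ,
\end{equation}
where $\kappa$ is the value of~(\ref{eq:Intro.density}) on a $k$-tuple of Weierstrass-type functions.

Several ingredients have antecedents. The limiting procedure in~(\ref{eq:Intro.density}) is that of Dixmier~\cite{Di}, and its use on non-smooth functions goes back to Connes' quantized calculus~\cite{Co}. Gimperlein--Goffeng~\cite{GG} computed Dixmier traces of Hankel operators with Weierstrass-type symbols and showed that they depend on $\omega$. Goffeng--Nest~\cite{GN} used such traces to define exotic cyclic cocycles. The passage from an alternating form to a cocycle follows the pattern of the Bott--Thurston cocycle and of Tsuboi's area functionals~\cite{Bo,Ts92}. Blowing up a leaf of an Anosov foliation is a form of Smale's derived-from-Anosov construction~\cite{Sm}. The way we control H\"older norms on the gaps is standard for Denjoy-type actions (see Tsuboi~\cite{Ts95} and Deroin--Kleptsyn--Navas~\cite{DKN}, where the exponents $1/k$ appear as thresholds for actions of free abelian groups).

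Here is the plan of the paper. Section~\ref{sec:Haefliger} recalls what we need about Haefliger structures. In Section~\ref{sec:density} we construct the density~(\ref{eq:Intro.density}), and in Section~\ref{sec:classes} we use it to define the classes $c_\omega$. Section~\ref{sec:Weierstrass} evaluates the density on Weierstrass-type functions. The foliations are built in Section~\ref{sec:actions}, and the formula~(\ref{eq:Intro.formula}) is derived in Section~\ref{sec:formula}. The main theorem and its consequences are in Section~\ref{sec:main}. An elementary lemma is proved in Appendix~\ref{sec:profile}.

Throughout, $k\geq2$ is a fixed integer and $\alpha:=\frac1k$.

\section{Haefliger Structures of H\"older Class}\label{sec:Haefliger}
This section fixes the terminology on Haefliger structures and on the sheaves that they carry. More details can be found in~\cite{Ha,Hu}.

\subsection{The classifying space}
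For a real number $r\geq1$, let $\Gamma^r$ be the groupoid of germs of orientation-preserving $C^r$ diffeomorphisms between open subsets of $\R$, with the sheaf topology. For $r=1+\alpha$ this means that the derivative is positive and locally $\alpha$-H\"older.

A \emph{$\Gamma^r$-structure} on a space $X$ is given by an open cover $(U_i)$ and by continuous maps $x_i:U_i\to\R$ and $\gamma_{ij}:U_i\cap U_j\to\Gamma^r$, where $\gamma_{ij}(p)$ is a germ from $x_j(p)$ to $x_i(p)$ and $\gamma_{ij}\gamma_{jl}=\gamma_{il}$. Two such cocycles define the same structure if they are contained in a third one. Two structures on $X$ are \emph{homotopic} if they are the ends of a structure on $X\times[0,1]$. A transversely oriented codimension one $C^r$ foliation is a $\Gamma^r$-structure on a manifold for which the $x_i$ are $C^r$ submersions.

\begin{theorem}[Haefliger~\cite{Ha}]
There is a CW complex $B\Gamma^r$ with a $\Gamma^r$-structure such that, for every CW complex $X$, pullback gives a bijection from $[X,B\Gamma^r]$ onto the set of homotopy classes of $\Gamma^r$-structures on $X$.
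\end{theorem}

Suppose that to each $\Gamma^r$-structure $\sF$ on a CW complex $X$ we assign a class $c(\sF)\in H^*(X;\R)$, compatibly with pullback. Homotopic structures then have the same class, and so $c$ is induced by a unique element of $H^*(B\Gamma^r;\R)$.

Two $\Gamma^r$-structures on closed oriented manifolds $M_0$ and $M_1$ are \emph{cobordant} if they extend to a $\Gamma^r$-structure on a compact oriented cobordism between $M_0$ and $M_1$. Cobordant structures have the same characteristic numbers.

\subsection{Transverse sheaves}
From now on $\Gamma:=\Gamma^{1+\alpha}$. This groupoid acts by pullback on the following sheaves on $\R$:
\begin{itemize}
\item the sheaf $\sC$ of locally $\alpha$-H\"older real functions;
\item the sheaf $\sL$ of locally Lipschitz real functions;
\item the sheaf $\sM$ of signed measures with a locally bounded density.
\end{itemize}
We have an equivariant exact sequence,
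\begin{equation}\label{eq:exact}
 0\longrightarrow\R\longrightarrow\sL\stackrel{d}{\longrightarrow}\sM\longrightarrow0 ,
\end{equation}
and the sequence of global sections over $\R$ is exact as well.

Let $\sS$ be a sheaf on $\R$ with an action of $\Gamma$. Given a $\Gamma$-structure on $X$, the germs $\gamma_{ij}$ glue the sheaves $x_i^{-1}\sS$ into a sheaf $\sS_X$ on $X$. The functor $\sS\mapsto\sS_X$ is exact, takes the constant sheaf to the constant sheaf, and commutes with pullback of $\Gamma$-structures.

\begin{example}\label{ex:flat}
Let $X$ be a connected manifold with fundamental group $G$, and let $\rho:G\to\Diff^{1+\alpha}_+(\R)$ be a homomorphism. Any continuous equivariant map $x:\widetilde X\to\R$ defines a $\Gamma$-structure on $X$, which is said to have \emph{holonomy} $\rho$. Namely, we choose local sections $e_i$ of $\widetilde X\to X$, write $e_i=g_{ij}e_j$, and let $x_i=x\circ e_i$ and $\gamma_{ij}=\rho(g_{ij})$. An equivariant homogeneous cochain $\phi:G^{p+1}\to\sS(\R)$ gives the \v{C}ech cochain that reads $\phi(1,g_{i_0i_1},\ldots,g_{i_0i_p})$ in the chart $x_{i_0}$. This is a chain map, and it is natural in $\sS$. For $\sS=\R$ it induces the usual map $H^*(G;\R)\to H^*(X;\R)$.
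\end{example}

\section{A Singular Density for H\"older Functions}\label{sec:density}
Here we make sense of~(\ref{eq:Intro.density}) and establish its invariance under changes of variable.

An \emph{extended limit} is a positive linear form $\omega$ on $\ell^\infty(\N)$ that agrees with the limit on convergent sequences. Its value on $(y_L)_{L\geq1}$ is written $\lim_{L\to\omega}y_L$.

Let $U\subset\R$ be open and let $a=(a_1,\ldots,a_k)\in\sC(U)^k$. For $t>0$ we form the matrix of increments,
\begin{equation*}
 \Delta_ta(x):=\big(a_l(x+it)-a_l(x)\big)_{1\leq i,l\leq k}.
\end{equation*}
If $K\subset U$ is compact, then there are $t_0>0$ and $C_K>0$ such that the entries are $\operatorname{O}(t^\alpha)$ on $K$, and
\begin{equation}\label{eq:det-bound}
 |\det\Delta_ta(x)|\leq C_K\,t \qquad \text{for $x\in K$ and $0<t\leq t_0$}.
\end{equation}

\begin{definition}
For a continuous function $\zeta$ with support in $K$, we set
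\begin{equation}\label{eq:density}
 \big\langle\Lambda_\omega(a),\zeta\big\rangle:=\lim_{L\to\omega}\frac1L\int_{e^{-L}}^{t_0}\int\zeta(x)\det\Delta_ta(x)\,dx\,\frac{dt}{t^2}.
\end{equation}
\end{definition}

By~(\ref{eq:det-bound}) the sequence in~(\ref{eq:density}) is bounded, and its extended limit does not depend on $t_0$.

\begin{proposition}\label{prop:density}
The formula~(\ref{eq:density}) defines an alternating $k$-linear morphism of sheaves $\Lambda_\omega:\sC^k\to\sM$ with the following properties.
\begin{enumerate}
\item $\Lambda_\omega(a)=0$ if some $a_l$ is locally H\"older with an exponent greater than $\alpha$.
\item $\Lambda_\omega(\chi a)=\chi^k\Lambda_\omega(a)$ for every smooth function $\chi$.
\item $\Lambda_\omega(a\circ\gamma)=\gamma^*\Lambda_\omega(a)$ for every orientation-preserving $C^1$ diffeomorphism $\gamma:U'\to U$.
\end{enumerate}
\end{proposition}
\begin{proof}
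By~(\ref{eq:det-bound}) we have $|\langle\Lambda_\omega(a),\zeta\rangle|\leq C_K\int|\zeta|\,dx$, and so $\Lambda_\omega(a)\in\sM(U)$. The definition is alternating and $k$-linear, and it commutes with restriction.

Observe that~(\ref{eq:density}) does not change if we add to $\det\Delta_ta(x)$ a term that is $\operatorname{o}(t)$ locally uniformly in $x$. This gives (1). It also gives (2), since $\Delta_t(\chi a)(x)=\chi(x)\Delta_ta(x)+\operatorname{O}(t)$.

To prove (3), note that $\gamma(x+it)=\gamma(x)+it\gamma'(x)+\operatorname{o}(t)$ locally uniformly in $x$. As $a$ is $\alpha$-H\"older, we get $\Delta_t(a\circ\gamma)(x)=\Delta_{t\gamma'(x)}a(\gamma(x))+\operatorname{o}(t^\alpha)$, and hence
\begin{equation*}
 \det\Delta_t(a\circ\gamma)(x)=\det\Delta_{t\gamma'(x)}a\big(\gamma(x)\big)+\operatorname{o}(t).
\end{equation*}
The substitution $(x',t')=(\gamma(x),t\gamma'(x))$ preserves the measure $t^{-2}dx\,dt$. It multiplies the two limits of the $t$-integration by factors that are bounded and bounded away from $0$. By~(\ref{eq:det-bound}), restoring these limits changes the double integral by $\operatorname{O}(1)$, which disappears after division by $L$. Therefore $\langle\Lambda_\omega(a\circ\gamma),\zeta\rangle=\langle\Lambda_\omega(a),\zeta\circ\gamma^{-1}\rangle$ for all $\zeta\in C_c(U')$.
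\end{proof}

\section{Characteristic Classes at the Critical Exponent}\label{sec:classes}
We now define the classes $c_\omega$ and represent them by explicit group cocycles.

Let $\sF=(U_i,x_i,\gamma_{ij})$ be a $\Gamma$-structure on a CW complex $X$. Let $a_{ij}$ be the section of $\sC_X$ over $U_i\cap U_j$ that reads $\log\gamma_{ji}'$ in the chart $x_i$. By the chain rule $(a_{ij})$ is a \v{C}ech cocycle. Its class $a(\sF)\in H^1(X;\sC_X)$ depends only on $\sF$. By Proposition~\ref{prop:density} the morphism $\Lambda_\omega$ is $\Gamma$-equivariant. We may thus apply it to the $k$-th cup power of $a(\sF)$ and obtain an element of $H^k(X;\sM_X)$. As $\Lambda_\omega$ is alternating, this element is represented by the cocycle
\begin{equation}\label{eq:Cech}
 \Lambda_\omega\big(a_{i_0i_1},a_{i_1i_2},\ldots,a_{i_{k-1}i_k}\big)=\Lambda_\omega\big(a_{i_0i_1},a_{i_0i_2},\ldots,a_{i_0i_k}\big).
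\end{equation}

\begin{definition}
The class $c_\omega(\sF)\in H^{k+1}(X;\R)$ is the image of $\Lambda_\omega(a(\sF)^{\cup k})$ under the connecting homomorphism of the sequence $0\to\R\to\sL_X\to\sM_X\to0$.
\end{definition}

Each step of this construction commutes with pullback. We therefore get a universal class,
\begin{equation*}
 c_\omega\in H^{k+1}\big(B\Gamma^{1+1/k};\R\big).
\end{equation*}

\begin{proposition}\label{prop:vanishing}
If $\sF$ is a $\Gamma^r$-structure with $r>1+\frac1k$, then $c_\omega(\sF)=0$.
\end{proposition}
\begin{proof}
The cocycle~(\ref{eq:Cech}) is zero by Proposition~\ref{prop:density}(1).
\end{proof}

Let $G$ be a group and $\rho:G\to\Diff^{1+\alpha}_+(\R)$ a homomorphism. Fix a point $x_*\in\R$. We set $a_g:=\log(\rho(g)^{-1})'$ and define
\begin{gather}
 \mu(g_0,\ldots,g_k):=\Lambda_\omega\big(a_{g_1}-a_{g_0},\ldots,a_{g_k}-a_{g_0}\big)\in\sM(\R),\label{eq:mu}\\
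 P(g_0,\ldots,g_k)(x):=\frac1{k+1}\sum_{i=0}^k\int_{\rho(g_i)x_*}^x\mu(g_0,\ldots,g_k),\label{eq:P}\\
 c_\rho(g_0,\ldots,g_{k+1}):=\sum_{l=0}^{k+1}(-1)^lP(g_0,\ldots,\widehat{g_l},\ldots,g_{k+1}).\label{eq:c}
\end{gather}

\begin{lemma}\label{lem:cocycle}
The functions~(\ref{eq:c}) are constant, and $c_\rho$ is a $G$-invariant homogeneous real cocycle. If $\sF$ is a $\Gamma$-structure on $X$ with holonomy $\rho$, then $c_\omega(\sF)$ is the image of $[c_\rho]$ under the map $H^{k+1}(G;\R)\to H^{k+1}(X;\R)$.
\end{lemma}
\begin{proof}
We have $a_{hg}=a_g\circ\rho(h)^{-1}+a_h$. Thus $(g_0,g_1)\mapsto a_{g_1}-a_{g_0}$ is an equivariant cocycle. The cochain $\mu$ is the image of its $k$-th cup power under $\Lambda_\omega$, and so it is an equivariant cocycle too. The cochain $P$ is equivariant, takes values in $\sL(\R)$, and satisfies $dP=\mu$. Hence its coboundary $c_\rho$ takes constant values and represents the image of $[\mu]$ under the connecting homomorphism of~(\ref{eq:exact}). The chain map of Example~\ref{ex:flat} takes $\mu$ to~(\ref{eq:Cech}) and commutes with connecting homomorphisms. This gives the last assertion.
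\end{proof}

\section{The Density of Weierstrass-Type Functions}\label{sec:Weierstrass}
The purpose of this section is to show that $\Lambda_\omega$ is non-zero and that it really depends on $\omega$. The test functions are vector-valued versions of those of~\cite{GG}.

For a smooth $1$-periodic map $v:\R\to\R^k$ we set
\begin{equation}\label{eq:I}
 I(v):=\int_0^\infty\int_0^1\det\Delta_tv(x)\,dx\,\frac{dt}{t^2}.
\end{equation}
The integral converges, since the determinant is $\operatorname{O}(\min(t^2,1))$. The next lemma is proved in Appendix~\ref{sec:profile}.

\begin{lemma}\label{lem:profile}
There is a smooth $1$-periodic map $v:\R\to\R^k$ such that $I(v)=1$.
\end{lemma}

We fix such a map $v$. Given an integer $\lambda\geq2$ and a set $S\subset\N$, we define
\begin{equation*}
 W_S(x):=\sum_{n\in S}\lambda^{-n\alpha}v(\lambda^nx),\qquad
 d_\omega(S):=\lim_{L\to\omega}\frac{\log\lambda}{L}\,\#\{n\in S;\ n\log\lambda\leq L\}.
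\end{equation*}
The map $W_S$ is $1$-periodic. It is $\alpha$-H\"older, because $\sum_n\lambda^{-n\alpha}\min(\lambda^nt,1)=\operatorname{O}(t^\alpha)$.

\begin{lemma}\label{lem:Weierstrass}
We have $\Lambda_\omega(W_S)=\kappa\,dx$, where the constant $\kappa$ satisfies
\begin{equation}\label{eq:kappa}
 \big|\kappa\log\lambda-d_\omega(S)\big|\leq C\lambda^{-\alpha}\log\lambda .
\end{equation}
Here $C$ depends only on $k$ and $v$.
\end{lemma}
\begin{proof}
For each $m\geq1$ the map $W_S(\cdot+\lambda^{-m})-W_S$ is a finite sum of smooth terms. By Proposition~\ref{prop:density}(1) and (3), the measure $\Lambda_\omega(W_S)$ is invariant under translation by $\lambda^{-m}$ for all $m$. Hence it is of the form $\kappa\,dx$. Testing it against a function whose integer translates add up to $1$ gives
\begin{equation}\label{eq:kappa-integral}
 \kappa=\lim_{L\to\omega}\frac1L\int_{e^{-L}}^1\int_0^1\det\Delta_tW_S(x)\,dx\,\frac{dt}{t^2}.
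\end{equation}

Let $n\geq1$ and $t=\lambda^{-n}\tau$ with $\lambda^{-1/2}\leq\tau\leq\lambda^{1/2}$. We bound the increments of the terms of index less than $n$ by means of $v'$, and those of the terms of index greater than $n$ by means of $v$. We find
\begin{equation*}
 \Delta_tW_S(x)=\lambda^{-n\alpha}\big(\mathbf 1_S(n)\Delta_\tau v(\lambda^nx)+E\big),\qquad |E|\leq C\big(\tau\lambda^{\alpha-1}+\lambda^{-\alpha}\big).
\end{equation*}
Recall that $\alpha\leq\frac12$. If $\tau\leq1$, then $|\Delta_\tau v|\leq C\tau$ and $|E|\leq C\lambda^{-\alpha}$. If $\tau\geq1$, then $|\Delta_\tau v|\leq C$ and $|E|\leq C\min(1,\tau\lambda^{-\alpha})$. In both cases, expanding the determinant gives
\begin{equation*}
 \big|\lambda^n\det\Delta_tW_S(x)-\mathbf 1_S(n)\det\Delta_\tau v(\lambda^nx)\big|\leq C\big(\tau\lambda^{-\alpha}+\lambda^{-1}\big).
\end{equation*}
The integral of the right-hand side against $\tau^{-2}d\tau$ over $[\lambda^{-1/2},\lambda^{1/2}]$ is $\operatorname{O}(\lambda^{-\alpha}\log\lambda)$. The part of~(\ref{eq:I}) that lies outside this interval is $\operatorname{O}(\lambda^{-1/2})$. As $t^{-2}dt=\lambda^n\tau^{-2}d\tau$, we obtain
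\begin{equation*}
 \int_{\lambda^{-n-1/2}}^{\lambda^{-n+1/2}}\int_0^1\det\Delta_tW_S(x)\,dx\,\frac{dt}{t^2}=\mathbf 1_S(n)+\operatorname{O}(\lambda^{-\alpha}\log\lambda),
\end{equation*}
uniformly in $n$ and $S$. Summing over $n\leq L/\log\lambda$ recovers the double integral in~(\ref{eq:kappa-integral}), up to a term that is bounded as $L\to\infty$. This proves~(\ref{eq:kappa}).
\end{proof}

Split $\{2,3,\ldots\}$ into infinite sets $Z_1,Z_2,\ldots$. Let $\omega_l$ be the limit along a free ultrafilter that contains the set $\{m!;\ m\in Z_l\}$.

\begin{proposition}\label{prop:Weierstrass}
The following holds for maps $\R\to\R^k$ that are $1$-periodic and $\alpha$-H\"older.
\begin{enumerate}
\item For every $\omega$ there is such a map $W$ with $\Lambda_\omega(W)=\kappa\,dx$ and $\kappa>0$.
\item For every $N$ there are such maps $W^1,\ldots,W^N$ with $\Lambda_{\omega_l}(W^i)=\kappa_{li}\,dx$, where the matrix $(\kappa_{li})_{1\leq l,i\leq N}$ is invertible.
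\end{enumerate}
\end{proposition}
\begin{proof}
For (1) we take $S=\N$ and $\lambda$ large in Lemma~\ref{lem:Weierstrass}. For (2), let $S_i$ be the set of all $n$ such that $(m-1)!<n\log\lambda\leq m!$ for some $m\in Z_i$, and let $W^i=W_{S_i}$. Since $(m-1)!/m!\to0$, we have $d_{\omega_l}(S_i)=\delta_{li}$. By~(\ref{eq:kappa}) the matrix $(\kappa_{li}\log\lambda)$ tends to the identity as $\lambda\to\infty$.
\end{proof}

\section{Denjoy-Type Actions of Polycyclic Groups}\label{sec:actions}
This section constructs the foliations on which $c_\omega$ will be evaluated.

\subsection{An almost conformal Anosov automorphism}
We write the points of $\R^k=\R^{k-1}\times\R$ as $z=(u(z),s(z))$.

\begin{lemma}
There are a lattice $\sO\subset\R^k$ and numbers $b_1,\ldots,b_{k-1}>0$, with sum $b$ and minimum $b_*$, such that:
\begin{enumerate}
\item the matrix $A=\operatorname{diag}(e^{b_1},\ldots,e^{b_{k-1}},e^{-b})$ satisfies $A\sO=\sO$;
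\item the map $s:\sO\to\R$ is injective and has dense image;
\item $b<kb_*$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\sO$ be the ring of integers of a totally real number field of degree $k$, mapped to $\R^k$ by the $k$ real embeddings. Then $s$ is injective, and its image is dense because it has rank $k\geq2$. Multiplication by the square of a unit is a positive diagonal matrix of determinant $1$ that preserves $\sO$. By Dirichlet's unit theorem the logarithms of these matrices form a lattice in the space of traceless diagonal matrices. Hence, for every $R$, one of them is at distance $\operatorname{O}(1)$ from $\operatorname{diag}(R,\ldots,R,-(k-1)R)$. We then have $b=(k-1)R+\operatorname{O}(1)$ and $b_*=R+\operatorname{O}(1)$, and it suffices to take $R$ large.
\end{proof}

Let $G:=\sO\rtimes_A\Z$. An element $g=(m,j)$ acts on $\R^k$, and on $\sO$, by $gz=A^jz+m$. This induces an increasing affine action on the coordinate $s$. The group $G$ also acts on $\widetilde M:=\R^k\times\R$ by $g(z,t)=(gz,t+j)$. The quotient $M$ is the mapping torus of $A$. It is a closed oriented aspherical manifold of dimension $k+1$.

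We denote the restriction of $A$ to $\R^{k-1}$ by the same letter. Every non-zero $u\in\R^{k-1}$ can be written in a unique way as
\begin{equation*}
 u=A^{T(u)}\xi(u),\qquad T(u)\in\R,\quad \xi(u)\in\bS^{k-2},
\end{equation*}
and the maps $T$ and $\xi$ are smooth. We set $T_+:=\max(T,0)$, with $T_+(0)=0$, and
\begin{equation*}
 w(u):=e^{-b_*T_+(u)},\qquad \ell_\nu:=w\big(u(\nu)\big)^k \quad (\nu\in\sO).
\end{equation*}

\begin{lemma}\label{lem:summable}
We have $\int_{\R^{k-1}}w(u)^kdu<\infty$, and $\sum_{|s(\nu)|\leq R}\ell_\nu<\infty$ for every $R>0$. The sum of the $\ell_\nu$ over each of the sets $\{\pm s(\nu)>0\}$ is infinite.
\end{lemma}
\begin{proof}
The set $\{T_+\leq n\}$ is contained in the box $\prod_i[-e^{nb_i},e^{nb_i}]$. Thus its volume is $\operatorname{O}(e^{nb})$, and so is the number of lattice points in $\{T_+\leq n\}\times[-R,R]$. The first two claims follow, since $\sum_ne^{n(b-kb_*)}<\infty$. For the last one, pick $\nu_0\in\sO$ with $s(\nu_0)>0$. If $n$ is large, then $\nu=\pm A^{-n}\nu_0$ satisfies $|u(\nu)|\leq1$, that is, $\ell_\nu=1$.
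\end{proof}

\subsection{Boundary values}
Let $\Sigma:=\bS^{k-2}\times(\R/\Z)$, oriented as the boundary of $\{|u|\leq1\}\times(\R/\Z)$. For $k=2$ it consists of two circles. We fix a smooth function $\eta$ on $\R$ that equals $0$ on $(-\infty,-1]$ and $1$ on $[0,\infty)$. Given a smooth map $\Phi:\Sigma\to\R^k$, we define a bounded smooth map $F:\R^{k-1}\times(\R/\Z)\to\R^k$ by
\begin{equation}\label{eq:F}
 F(u,t):=\eta\big(T(u)\big)\,\Phi\big(\xi(u),T(u)+t\big),\qquad F(0,t):=0 .
\end{equation}
For $j\in\R$ we have
\begin{equation}\label{eq:homogeneity}
 T(A^ju)=T(u)+j,\qquad F(A^ju,t-j)=F(u,t),
\end{equation}
where the second equality holds when $T(u)\geq0$ and $T(u)+j\geq0$.

\begin{lemma}\label{lem:increments}
We have $|\nabla_uF(u,t)|\leq Cw(u)$. Moreover, for every $R>0$ there is $C_R>0$ such that
\begin{equation}\label{eq:increments}
 \big|T_+(u')-T_+(u)-j\big|+\big|F(u',t-j)-F(u,t)\big|\leq C_R\,w(u)
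\end{equation}
whenever $j\in[-R,R]$ and $|u'-A^ju|\leq R$.
\end{lemma}
\begin{proof}
If $u$ stays in a bounded set, then the left-hand sides are bounded and $w(u)$ is bounded away from $0$. We may therefore assume that $|u|$ is large.

Let $T(u_0)\geq1$ and $j_0=1-T(u_0)$. The point $A^{j_0}u_0$ lies in the compact set $\{T=1\}$, and the norm of $A^{j_0}$ on $\R^{k-1}$ is $e^{b_*}w(u_0)$. Differentiating~(\ref{eq:homogeneity}) at $u_0$, with $j=j_0$, gives
\begin{equation*}
 |\nabla T|+|\nabla_uF|\leq Cw\qquad\text{on $\{T\geq1\}$}.
\end{equation*}
For $|u|$ large the segment from $A^ju$ to $u'$ lies in $\{T\geq1\}$. As $\nabla T$ is bounded there, we have $T=T(u)+\operatorname{O}(1)$, and hence $w=\operatorname{O}(w(u))$, along this segment. The mean value theorem and~(\ref{eq:homogeneity}) then yield~(\ref{eq:increments}).
\end{proof}

\subsection{The actions}
We fix a function $\chi\in C_c^\infty((\frac13,\frac23))$ with $\int\chi^kdy=1$. We also fix a smooth vector field on $[0,1]$ that equals $y\partial_y$ near $0$, equals $(y-1)\partial_y$ near $1$, and vanishes on $[\frac13,\frac23]$. Its flow $(\psi_\tau)_{\tau\in\R}$ fixes $[\frac13,\frac23]$ pointwise, and $\psi_\tau'(0)=\psi_\tau'(1)=e^\tau$.

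Let $\Phi$ be as above, and let $W:\R\to\R^k$ be $1$-periodic and $\alpha$-H\"older. For $\nu\in\sO$ and $y\in[0,1]$ we set
\begin{equation*}
 F_\nu:=F\big(u(\nu),0\big),\qquad f_\nu(y):=\chi(y)\big\langle F_\nu,W(y)\big\rangle,\qquad L_\nu:=\ell_\nu\int_0^1e^{f_\nu(y)}dy .
\end{equation*}
The functions $f_\nu$ are uniformly bounded, and so $L_\nu$ is comparable to $\ell_\nu$.

By Lemma~\ref{lem:summable} the measure $\sum_\nu L_\nu\delta_{s(\nu)}$ is locally finite and has infinite mass on both half-lines. Its distribution function is a strictly increasing pure jump function that is unbounded above and below. Let $I_\nu$ be the open interval that this function skips at $s(\nu)$. The intervals $I_\nu$ are disjoint, have length $L_\nu$, and are ordered like the points $s(\nu)$. Their union has full measure in $\R$. The generalized inverse of the distribution function is a continuous, non-decreasing and proper map $\pi:\R\to\R$ that equals $s(\nu)$ on $I_\nu$.

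Let $\varphi_\nu:[0,1]\to\overline{I_\nu}$ be the diffeomorphism with $\varphi_\nu'=\ell_\nu e^{f_\nu}$. For $g=(m,j)\in G$ we define
\begin{equation}\label{eq:rho}
 \rho(g):=\varphi_{g\nu}\circ\psi_{\tau(g,\nu)}\circ\varphi_\nu^{-1}\quad\text{on $I_\nu$},\qquad
 \tau(g,\nu):=\log\ell_\nu-\log\ell_{g\nu}-kb_*j .
\end{equation}

\begin{proposition}\label{prop:action}
The formula~(\ref{eq:rho}) defines a homomorphism $\rho=\rho_{W,\Phi}:G\to\Diff_+^{1+\alpha}(\R)$. Any two of these homomorphisms are conjugate by an increasing bi-Lipschitz homeomorphism of $\R$.
\end{proposition}
\begin{proof}
The map $\rho(g)$ is an increasing bijection of the dense set $\bigcup_\nu I_\nu$, and so it extends to a homeomorphism of $\R$. As $\tau(gg',\nu)=\tau(g,g'\nu)+\tau(g',\nu)$, we obtain an action of $G$.

Fix $g=(m,j)$ and write $\tau=\tau(g,\nu)$. Since $f_{g\nu}$ is supported in $[\frac13,\frac23]$, we have $f_{g\nu}\circ\psi_\tau=f_{g\nu}$. Thus,
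\begin{equation}\label{eq:log-derivative}
 \log\rho(g)'\circ\varphi_\nu=-kb_*j+E_\nu,\qquad E_\nu:=(\log\psi_\tau'-\tau)+(f_{g\nu}-f_\nu).
\end{equation}
The function $E_\nu$ vanishes at $0$ and $1$. We have $\tau=kb_*\big(T_+(u(g\nu))-T_+(u(\nu))-j\big)$, and $j$ is an integer. Hence Lemma~\ref{lem:increments} gives
\begin{equation*}
 |\tau|+|F_{g\nu}-F_\nu|\leq C\,w\big(u(\nu)\big)=C\ell_\nu^{\alpha},
\end{equation*}
where $C$ does not depend on $\nu$. For bounded $\tau$ the $C^1$-norm of $\log\psi'_\tau-\tau$ is $\operatorname{O}(|\tau|)$. It follows that the $\alpha$-H\"older constant of $E_\nu$ is $\operatorname{O}(\ell_\nu^\alpha)$. The Lipschitz constant of $\varphi_\nu^{-1}$ is $\operatorname{O}(\ell_\nu^{-1})$. Therefore, the $\alpha$-H\"older constants of the functions $E_\nu\circ\varphi_\nu^{-1}$ have a common bound $C'$.

Let $E$ be the function that equals $E_\nu\circ\varphi_\nu^{-1}$ on each $I_\nu$ and is zero elsewhere. As the pieces vanish at the endpoints of the intervals, $E$ is $\alpha$-H\"older on $\R$ with constant at most $2C'$. The set $\bigcup_\nu I_\nu$ has full measure and is preserved by $\rho(g)$. Hence
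\begin{equation*}
 \rho(g)(x')-\rho(g)(x)=\int_x^{x'}e^{-kb_*j+E(y)}dy\qquad\text{for all $x<x'$}.
\end{equation*}
This shows that $\rho(g)\in\Diff_+^{1+\alpha}(\R)$.

Finally, let $\rho^0$, $I^0_\nu$ and $\varphi_\nu^0$ correspond to $\Phi=0$. The maps $\varphi_\nu\circ(\varphi_\nu^0)^{-1}:I_\nu^0\to I_\nu$ extend to an increasing homeomorphism of $\R$. It conjugates $\rho^0$ to $\rho$, because $\tau(g,\nu)$ does not depend on $W$ or $\Phi$. Its derivative on $I_\nu^0$ is $e^{f_\nu}\circ(\varphi_\nu^0)^{-1}$, and both families of intervals have full measure. Thus it is bi-Lipschitz.
\end{proof}

\subsection{The foliations}
Given $\rho=\rho_{W,\Phi}$, we let $G$ act on $\R^{k-1}\times\R\times\R$ by
\begin{equation*}
 g(u,x,t)=\big(A^ju+u(m),\,\rho(g)x,\,t+j\big),\qquad g=(m,j).
\end{equation*}
The map $(u,x,t)\mapsto(u,\pi(x),t)$ onto $\widetilde M$ is proper and equivariant. Therefore this action is free, properly discontinuous and cocompact. The quotient $M_\rho$ is a closed oriented $C^{1+\alpha}$ manifold of dimension $k+1$. The induced map $M_\rho\to M$ is a homotopy equivalence, and it has degree one since $\pi$ is non-decreasing.

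\begin{definition}
$\sF_\rho$ is the foliation of $M_\rho$ by the images of the level sets of $x$.
\end{definition}

This is a transversely oriented codimension one foliation of class $C^{1+\alpha}$ with holonomy $\rho$. By Proposition~\ref{prop:action}, any two of the foliations $\sF_\rho$ are conjugate by an orientation-preserving bi-Lipschitz homeomorphism of the underlying manifolds. By Lemma~\ref{lem:cocycle} we have
\begin{equation}\label{eq:number}
 \big\langle c_\omega(\sF_\rho),[M_\rho]\big\rangle=\big\langle[c_\rho],[M]\big\rangle,
\end{equation}
where $H^*(G;\R)$ is identified with $H^*(M;\R)$.

\section{Integration Formula for the Characteristic Numbers}\label{sec:formula}
We turn to the computation of~(\ref{eq:number}). We set
\begin{equation*}
 V(\Phi):=\int_\Sigma\Phi_1\,d\Phi_2\wedge\cdots\wedge d\Phi_k .
\end{equation*}

\begin{proposition}\label{prop:formula}
Assume that $\Lambda_\omega(W)=\kappa\,dx$ with $\kappa\in\R$, and let $\rho=\rho_{W,\Phi}$. Then
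\begin{equation}\label{eq:formula}
 \big\langle c_\omega(\sF_\rho),[M_\rho]\big\rangle=\pm k!\,\kappa\,V(\Phi),
\end{equation}
where the sign does not depend on $\omega$, $W$ or $\Phi$.
\end{proposition}

We first write the cocycle $c_\rho$ as a sum over the gaps. We choose the base point $x_*$ so that $s_*:=\pi(x_*)$ is not in $s(\sO)$. For $\nu\in\sO$ we let $\theta(\nu)=1$ if $s(\nu)<s_*$ and $\theta(\nu)=0$ otherwise, and we set
\begin{equation*}
 \Psi(\nu):=\big(\theta(\nu),F_\nu\big)\in\R^{k+1}.
\end{equation*}

\begin{lemma}\label{lem:gaps}
For all $g_0,\ldots,g_{k+1}$ in $G$ we have
\begin{equation}\label{eq:gaps}
 c_\rho(g_0,\ldots,g_{k+1})=-\frac{\kappa}{k+1}\sum_{\nu\in\sO}\det\big(1,\Psi(g_i^{-1}\nu)\big)_{0\leq i\leq k+1},
\end{equation}
where the matrix is given by its rows and the series converges absolutely.
\end{lemma}
\begin{proof}
By~(\ref{eq:log-derivative}), applied to $g_i^{-1}$, the function $(a_{g_i}-a_{g_0})\circ\varphi_\nu$ agrees with $\chi\langle F_{g_i^{-1}\nu}-F_{g_0^{-1}\nu},W\rangle$ up to a smooth function. By Proposition~\ref{prop:density} the measure~(\ref{eq:mu}) therefore satisfies
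\begin{equation*}
 \varphi_\nu^*\,\mu(g_0,\ldots,g_k)=\kappa D_\nu(g_0,\ldots,g_k)\,\chi^kdy,\qquad
 D_\nu(g_0,\ldots,g_k):=\det\big(1,F_{g_i^{-1}\nu}\big)_{0\leq i\leq k}.
\end{equation*}
Thus it gives mass $\kappa D_\nu$ to $I_\nu$. Being absolutely continuous, it gives no mass to the complement of the gaps. Note that $D_\nu=\operatorname{O}(\ell_\nu)$ by Lemma~\ref{lem:increments}.

The point $\rho(g)x_*$ lies to the right of $I_\nu$ if $\theta(g^{-1}\nu)=1$, and to the left of it otherwise. Evaluating~(\ref{eq:P}) at $x_*$, we get
\begin{equation*}
 P(g_0,\ldots,g_k)(x_*)=\kappa\sum_\nu D_\nu(g_0,\ldots,g_k)\Big(\theta(\nu)-\frac1{k+1}\sum_{i=0}^k\theta(g_i^{-1}\nu)\Big).
\end{equation*}
The last factor vanishes when $|s(\nu)|$ is large, and so the series converges absolutely by Lemma~\ref{lem:summable}. Set $D_\nu^l=D_\nu(g_0,\ldots,\widehat{g_l},\ldots,g_{k+1})$. We have $\sum_l(-1)^lD_\nu^l=0$, since this is the expansion of a determinant with two columns of $1$'s. Hence~(\ref{eq:c}) reduces to
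\begin{equation*}
 c_\rho(g_0,\ldots,g_{k+1})=\frac{\kappa}{k+1}\sum_\nu\sum_{l=0}^{k+1}(-1)^l\theta(g_l^{-1}\nu)D_\nu^l .
\end{equation*}
This is the expansion of~(\ref{eq:gaps}) along the second column.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:formula}]
We proceed in three steps.

\smallskip
\emph{Step 1: unfolding.} Choose $p\in C_c^\infty(\widetilde M)$ such that the functions $p_g:=p\circ g^{-1}$, $g\in G$, add up to $1$. The de Rham class of an invariant homogeneous cocycle $c$ of degree $k+1$ is represented by the $G$-invariant form
\begin{equation*}
 \sum_{g_0,\ldots,g_{k+1}}c(g_0,\ldots,g_{k+1})\,p_{g_0}\,dp_{g_1}\wedge\cdots\wedge dp_{g_{k+1}} .
\end{equation*}
For $\nu\in\sO$ we define a smooth map $\Psi^\nu:\widetilde M\to\R^{k+1}$ and a form $\Omega_\nu$ by
\begin{equation*}
 \Psi^\nu:=\sum_gp_g\,\Psi(g^{-1}\nu),\qquad \Omega_\nu:=d\Psi_0^\nu\wedge\cdots\wedge d\Psi_k^\nu .
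\end{equation*}
We insert~(\ref{eq:gaps}) and use that the determinant is linear in each row, with $\sum p_g=1$ and $\sum dp_g=0$. The term of index $\nu$ contributes $(k+1)!\,\Omega_\nu$, and so $[c_\rho]$ is represented by $-k!\,\kappa\sum_\nu\Omega_\nu$.

The form $\Omega_\nu$ is the translate of $\Omega_0$ by $\nu$. A fundamental domain for $G$ is the product of a fundamental domain for $\sO$ with $[0,1]$. Moreover, $\Psi^0$ is invariant under the subgroup $\{0\}\times\Z$ of $G$, which fixes $0\in\sO$. Let $\widehat M$ be the quotient of $\widetilde M$ by this subgroup. Provided that $\Omega_0$ is integrable on $\widehat M$, which we check in Step~2, we get
\begin{equation}\label{eq:unfolded}
 \big\langle[c_\rho],[M]\big\rangle=-k!\,\kappa\int_{\R^k\times[0,1]}\Omega_0=-k!\,\kappa\int_{\widehat M}\Omega_0 .
\end{equation}

\smallskip
\emph{Step 2: comparison with a product.} We equip $\widetilde M$ and $\widehat M$ with the complete $G$-invariant metric $|A^{-t}dz|^2+dt^2$. The coordinates $q:=-A^{-t}z$ and $t$ identify $\widehat M$ with $\R^k\times(\R/\Z)$, and the volume element is $dq\,dt$. From now on we write $q=(u,s)$, and we regard $w=w(u)$ and $F=F(u,t)$ as functions on $\widehat M$.

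An orthonormal frame is formed by the vector fields $\partial_{q_i}$ and by the derivative in $t$ at fixed $z$. The latter annihilates $F$ on $\{T>0\}$ by~(\ref{eq:homogeneity}), and it takes $F$ to a bounded function on $\{|u|\leq1\}$. Together with Lemma~\ref{lem:increments} this gives $|dF|\leq Cw$.

Write $\Psi^0=(\theta^0,F^0)$. Suppose that $(z,t)$ is in the support of $p_g$, where $g=(m,j)$. Then $j':=t-j$ and $A^{-j}(z-m)$ are bounded, and
\begin{equation}\label{eq:near}
 g^{-1}0=-A^{-j}m=A^{j'}q+\operatorname{O}(1).
\end{equation}
As $t-j'$ is an integer, Lemma~\ref{lem:increments} gives $|F_{g^{-1}0}-F(u,t)|\leq Cw$. Only boundedly many $g$ occur at each point, and the forms $dp_g$ are uniformly bounded. Using $\sum p_g=1$ and $\sum dp_g=0$ again, we arrive at
\begin{equation}\label{eq:bounds}
 |F^0-F|+|dF^0|+|dF|\leq Cw .
\end{equation}
By~(\ref{eq:near}) there is also $R>0$ such that $\theta^0=1$ for $s\leq-R$ and $\theta^0=0$ for $s\geq R$. Let $\vartheta$ be a smooth function of $s$ alone with the same two properties. Then $\theta^0-\vartheta$, $d\theta^0$ and $d\vartheta$ are bounded and supported in the slab $\{|s|\leq R\}$.

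Set $\Omega':=d\vartheta\wedge dF_1\wedge\cdots\wedge dF_k$, where the $F_i$ are the components of $F$. Replacing the factors one at a time, we find that $\Omega_0-\Omega'=d\sigma$, where
\begin{align*}
 \sigma={}&(\theta^0-\vartheta)\,dF_1^0\wedge\cdots\wedge dF_k^0\\
 &+\sum_{i=1}^k(-1)^i(F_i^0-F_i)\,d\vartheta\wedge dF_1\wedge\cdots\wedge dF_{i-1}\wedge dF_{i+1}^0\wedge\cdots\wedge dF_k^0 .
\end{align*}
The forms $\Omega_0$, $\Omega'$ and $\sigma$ are supported in the slab, and they are $\operatorname{O}(w^k)$ by~(\ref{eq:bounds}). By Lemma~\ref{lem:summable} they are integrable. Since $\widehat M$ is complete, there are $\zeta_n\in C_c^\infty(\widehat M)$ with $0\leq\zeta_n\leq1$, $\zeta_n\to1$ pointwise and $\sup|d\zeta_n|\to0$. Thus $\int d\sigma=-\lim\int d\zeta_n\wedge\sigma=0$, and so
\begin{equation}\label{eq:comparison}
 \int_{\widehat M}\Omega_0=\int_{\widehat M}\Omega' .
\end{equation}

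\smallskip
\emph{Step 3: Stokes' formula.} Integration in $s$ gives
\begin{equation*}
 \int_{\widehat M}\Omega'=\pm\int_{\R^{k-1}\times(\R/\Z)}dF_1\wedge\cdots\wedge dF_k .
\end{equation*}
On $\{|u|\geq1\}$ the map~(\ref{eq:F}) factors through $\Sigma$, which has dimension $k-1$. Hence the integrand vanishes there. On $\{|u|=1\}$ we have $F=\Phi$. By Stokes' formula the last integral is equal to $V(\Phi)$. In view of~(\ref{eq:number}), (\ref{eq:unfolded}) and~(\ref{eq:comparison}), this proves~(\ref{eq:formula}).
\end{proof}

\begin{remark}
The inequality $b<kb_*$ is what allows a map with arbitrary boundary values $\Phi$ to have $k$-summable increments along the blown-up leaf. This is the familiar mechanism behind the non-vanishing of the first $L^p$-cohomology of negatively curved homogeneous spaces (see Pansu~\cite{Pa}). The number $V(\Phi)$ may be regarded as a $k$-fold cup product of $L^k$-classes.
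\end{remark}

\section{Homology of the Classifying Space and Foliated Cobordism}\label{sec:main}
Putting together the results of Sections~\ref{sec:Weierstrass}--\ref{sec:formula}, we obtain the main theorem.

\begin{theorem}\label{thm:main}
Let $k\geq2$ be an integer.
\begin{enumerate}
\item Let $\omega$ be an extended limit. There are transversely oriented codimension one foliations $\sF_y$, $y\in\R$, of class $C^{1+1/k}$ on closed oriented $(k+1)$-manifolds $M_y$ such that
\begin{equation*}
 \big\langle c_\omega(\sF_y),[M_y]\big\rangle=y\qquad\text{for all $y\in\R$}.
\end{equation*}
Any two of them are bi-Lipschitz conjugate. In particular, $c_\omega:H_{k+1}(B\Gamma^{1+1/k};\Z)\to\R$ is surjective.
\item The classes $c_{\omega_1},c_{\omega_2},\ldots$ are linearly independent in $H^{k+1}(B\Gamma^{1+1/k};\R)$.
\end{enumerate}
\end{theorem}
\begin{proof}
The number $V(\Phi)$ takes all real values. Indeed, we may choose $\Phi_2,\ldots,\Phi_k$ to be coordinates on some open subset of $\Sigma$, and $\Phi_1$ to be any multiple of a bump function supported there. Take $W$ as in Proposition~\ref{prop:Weierstrass}(1). By Proposition~\ref{prop:formula} the characteristic numbers of the foliations $\sF_\rho$, with $\rho=\rho_{W,\Phi}$, range over $\R$. We saw in Section~\ref{sec:actions} that these foliations are bi-Lipschitz conjugate. This proves (1).

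Suppose that $\sum_{l\leq N}y_lc_{\omega_l}=0$ with $y_l\in\R$. Take $\Phi$ with $V(\Phi)\neq0$, and take $W^1,\ldots,W^N$ as in Proposition~\ref{prop:Weierstrass}(2). Evaluating on the foliation defined by $(W^i,\Phi)$ gives $\sum_ly_l\kappa_{li}=0$ for $i=1,\ldots,N$. As $(\kappa_{li})$ is invertible, all the $y_l$ vanish. This proves (2).
\end{proof}

The first consequence answers the question raised in the introduction.

\begin{corollary}
For every $k\geq2$ the space $B\Gamma^{1+1/k}$ is not $(k+1)$-connected. In particular, there is no $\epsilon>0$ such that $B\Gamma^r$ is weakly contractible for all $r\in[1,1+\epsilon)$.
\end{corollary}

Characteristic numbers are cobordism invariants. Hence Theorem~\ref{thm:main} and Proposition~\ref{prop:vanishing} give a counterpart of Thurston's non-cobordant foliations in every dimension $\geq3$.

\begin{corollary}\label{cor:cobordism}
The foliations $\sF_y$, $y\in\R$, are pairwise non-cobordant as $\Gamma^{1+1/k}$-structures. For $y\neq0$ the foliation $\sF_y$ is not cobordant, in this sense, to any $\Gamma^r$-structure with $r>1+\frac1k$.
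\end{corollary}

The cocycle $c_\rho$ is the pullback under $\rho$ of the cocycle~(\ref{eq:c}) of the identity representation. We therefore also have the following result.

\begin{corollary}
For every $k\geq2$ the $(k+1)$-th integral homology group of the discrete group $\Diff_+^{1+1/k}(\R)$ surjects onto $\R$.
\end{corollary}

\begin{remark}
We do not determine the homotopy type of $B\Gamma^{1+1/k}$. In particular, we make no claim about its homology in degrees $\leq k$. The construction relies on the equality $k\alpha=1$, and it gives no information on $B\Gamma^{1+\alpha}$ when $1/\alpha$ is not an integer.
\end{remark}

\appendix

\section{Proof of Lemma~\ref{lem:profile}}\label{sec:profile}
As $I(v)$ is linear in each component of $v$, it is enough to find $v$ with $I(v)\neq0$. For $h\in C_c^\infty(\R;\R^k)$ we set
\begin{equation*}
 J(h):=\int_0^\infty\int_\R\det\Delta_th(x)\,dx\,\frac{dt}{t^2}.
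\end{equation*}
Note that $\det\Delta_th(x)$ is the determinant of the matrix with rows $(1,h(x+it))$, $0\leq i\leq k$. It vanishes when $t$ exceeds the diameter of the support of $h$. Moreover, $J(h(R\,\cdot))=J(h)$ for all $R>0$.

Let $v_R(x)=\sum_{n\in\Z}h(R(x+n))$, with $R$ large. If $t\leq\frac1{2k}$, then the points $x,x+t,\ldots,x+kt$ meet the support of at most one term of this sum. Thus the range $t\leq\frac1{2k}$ contributes exactly $J(h)$ to $I(v_R)$. For larger $t$ the inner integral in~(\ref{eq:I}) is $\operatorname{O}(R^{-1})$. Hence $I(v_R)\to J(h)$ as $R\to\infty$, and it remains to find $h$ with $J(h)\neq0$.

Suppose that $k=2$, and set $K(t)=\int\big(h_1(x)h_2(x+t)-h_2(x)h_1(x+t)\big)dx$. Then $\int\det\Delta_th\,dx=2K(t)-K(2t)$ and $K(0)=0$. Therefore,
\begin{equation*}
 J(h)=\lim_{\epsilon\to0}\,2\int_\epsilon^{2\epsilon}K(t)\frac{dt}{t^2}=2\log2\cdot K'(0)=4\log2\int h_1h_2'\,dx .
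\end{equation*}
This is non-zero if $h_1=h_2'\neq0$.

Suppose now that $k\geq3$. Let $\epsilon>0$ be small, and let $\beta\geq0$ be smooth, supported in $[-\epsilon,\epsilon]$, and positive at $0$. We take $h_1(x)=\beta(x)$ and $h_l(x)=\beta(x-l)$ for $2\leq l\leq k$. If $\det\Delta_th(x)\neq0$, then the support of each $h_l$ contains a point $x+i_lt$, and $0\leq i_1<\cdots<i_k\leq k$. The indices $l=2,3$ give $t\leq1+2\epsilon$. The indices $l=1,k$ give $(i_k-i_1)t\geq k-2\epsilon$. For small $\epsilon$ this forces $i_1=0$ and $i_k=k$. It follows that $|x+it-i|\leq\epsilon$ for all $i$. The row of index $i=1$ is then $(1,0,\ldots,0)$, and expanding along it gives
\begin{equation*}
 \det\Delta_th(x)=-h_1(x)\prod_{l=2}^kh_l(x+lt).
\end{equation*}
Thus $\det\Delta_th(x)\leq0$ for all $x$ and $t>0$. The same formula holds near $(x,t)=(0,1)$, where its value is negative. Hence $J(h)<0$. \qed

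\begin{thebibliography}{99}

\bibitem{Bo} R.~Bott, \emph{On the characteristic classes of groups of diffeomorphisms}. Enseign. Math. \textbf{23} (1977), 209--220.

\bibitem{Co} A.~Connes, \emph{Noncommutative geometry}. Academic Press, San Diego, 1994.

\bibitem{DKN} B.~Deroin, V.~Kleptsyn, A.~Navas, \emph{Sur la dynamique unidimensionnelle en r\'egularit\'e interm\'ediaire}. Acta Math. \textbf{199} (2007), 199--262.

\bibitem{Di} J.~Dixmier, \emph{Existence de traces non normales}. C. R. Acad. Sci. Paris S\'er. A-B \textbf{262} (1966), A1107--A1108.

\bibitem{GG} H.~Gimperlein, M.~Goffeng, \emph{Nonclassical spectral asymptotics and Dixmier traces: from circles to contact manifolds}. Forum Math. Sigma \textbf{5} (2017), e3.

\bibitem{GV} C.~Godbillon, J.~Vey, \emph{Un invariant des feuilletages de codimension 1}. C. R. Acad. Sci. Paris S\'er. A-B \textbf{273} (1971), A92--A95.

\bibitem{GN} M.~Goffeng, R.~Nest, \emph{Exotic cyclic cohomology classes and Lipschitz algebras}. arXiv:2204.00361.

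\bibitem{Ha} A.~Haefliger, \emph{Homotopy and integrability}. Manifolds--Amsterdam 1970, Lecture Notes in Math. 197, Springer, Berlin, 1971.

\bibitem{Hu} S.~Hurder, \emph{Classifying foliations}. Foliations, geometry, and topology, Contemp. Math. 498, Amer. Math. Soc., Providence, 2009. arXiv:0804.1240.

\bibitem{HK} S.~Hurder, A.~Katok, \emph{Differentiability, rigidity and Godbillon--Vey classes for Anosov flows}. Publ. Math. IH\'ES \textbf{72} (1990), 5--61.

\bibitem{Pa} P.~Pansu, \emph{Cohomologie $L^p$ en degr\'e 1 des espaces homog\`enes}. Potential Anal. \textbf{27} (2007), 151--165.

\bibitem{Sm} S.~Smale, \emph{Differentiable dynamical systems}. Bull. Amer. Math. Soc. \textbf{73} (1967), 747--817.

\bibitem{Th} W.~Thurston, \emph{Noncobordant foliations of $S^3$}. Bull. Amer. Math. Soc. \textbf{78} (1972), 511--514.

\bibitem{Ts89} T.~Tsuboi, \emph{On the foliated products of class $C^1$}. Ann. of Math. \textbf{130} (1989), 227--271.

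\bibitem{Ts92} T.~Tsuboi, \emph{Area functionals and Godbillon--Vey cocycles}. Ann. Inst. Fourier \textbf{42} (1992), 421--447.

\bibitem{Ts95} T.~Tsuboi, \emph{Homological and dynamical study on certain groups of Lipschitz homeomorphisms of the circle}. J. Math. Soc. Japan \textbf{47} (1995), 1--30.

\end{thebibliography}

\end{document}
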